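# Deterministic and Adversarially Robust Sketches for Edit Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ and $y$ be strings of length at most $n$ over an alphabet $\{0,1,\ldots,n^{O(1)}\}$, held by two parties who cannot communicate. We describe a deterministic sketch of $k^4\log^{O(1)} n$ bits such that, whenever the edit distance between $x$ and $y$ is at most $k$, an optimal edit script can be read from the two sketches alone in $\mathrm{poly}(k,\log n)$ time. The sketch is computed in one pass with $\mathrm{poly}(k,\log n)$ space. A deterministic sketch shorter than $n$ bits needs the promise on the distance. We remove the promise using any collision-resistant hash function with $\lambda$-bit values. The resulting sketch has $k^2\lambda^{O(1)}$ bits, and an adversary who knows the whole scheme cannot make it err without finding a collision. To our knowledge, these are the first deterministic sketch of size $\mathrm{poly}(k,\log n)$ and the first robust property-preserving hash function for exact edit distance.

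**Keywords:** edit distance, sketching, derandomization, locally consistent parsing, property-preserving hashing

## 1 Introduction

An edit distance sketch with threshold $k$ maps each string, separately, to a short bit string. A referee who sees only the sketches of $x$ and $y$ must find the edit distance $\mathrm{ED}(x,y)$ and an optimal edit script, provided $\mathrm{ED}(x,y)\le k$. Belazzougui and Zhang [1] gave the first such sketch, of size $O(k^8\log^5 n)$. The size was later reduced to $\tilde O(k^3)$ [15], to $\tilde O(k^2)$ [3, 16], and to $k\cdot 2^{O(\sqrt{\log n\log\log n})}$ [18].

All these sketches use shared randomness and assume that the strings are chosen independently of it. For Hamming distance this assumption can be dropped in two ways:

1. Under the promise that the distance is at most $k$, the syndromes of a linear code reveal all mismatches deterministically. The promise is necessary, since otherwise distinct strings need distinct sketches.
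2. Without the promise, one can withstand an efficient adversary who picks the strings after seeing the sketching function. Such *robust property-preserving hash functions* were introduced by Boyle et al. [4] and built for exact Hamming distance in [9, 10, 14].

As far as we know, both questions were open for edit distance. The usual derandomization by repetition and a union bound does not help, because it needs $\Omega(n)$ repetitions. Deterministic document exchange [6, 13] and edit-correcting codes [5, 11] solve a different problem, in which the decoder holds one of the strings in full.

We answer both questions positively. Theorem 8 gives a deterministic sketch of $\tilde O(k^4)$ bits. Theorem 9 gives a robust sketch of $k^2\lambda^{O(1)}$ bits from any collision-resistant hash function. Our starting point is the block hierarchy with which Kosolobov [17] removed Karp–Rabin fingerprints from compressed indexes. We do not claim that the exponents of $k$ are optimal: the only lower bound we know is the $\Omega(k\log\frac nk)$ inherited from Hamming distance.

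Throughout, $1\le k\le n$, the number $n$ is sufficiently large, and $\tilde O$ hides factors $\log^{O(1)} n$. Positions start at $0$. An *edit script* lists insertions, deletions and substitutions that turn $x$ into $y$, together with their positions and letters. It *matches*, in order, the letters of $x$ and $y$ that it leaves untouched. Until Section 7 we assume $\mathrm{ED}(x,y)\le k$ and fix an optimal script $\mathcal A$, which is used only in the analysis. Fields $\mathrm{GF}(2^b)$ are constructed deterministically in $\mathrm{poly}(b)$ time [25].

## 2 Main Ideas

Positions are poor addresses, since one insertion changes all later ones. Suppose instead that we mark some places in both strings by a local rule, and that no edit creates or destroys a mark. Then the number of preceding marks is an address on which $x$ and $y$ agree, and we face a Hamming problem. We call such a marking a *ruler*.

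Bhattacharya and Koucký [3] obtain a ruler by randomly hashing the blocks of a locally consistent parsing. Brakensiek et al. [5] mark the occurrences of several fixed patterns and take a majority vote, which works for strings in which every pattern is frequent. We use both ideas, but we need a short fixed list of rulers that serves all strings. The obstacle is naming the blocks. Any short list of hash functions has common collisions on long blocks, so a string can consist of distinct blocks that all rulers treat alike.

The index of [17] builds a hierarchy of blocks by two steps of deterministic coin tossing, replaces repeated blocks by pointers to their leftmost copies, and derives collision-free fingerprints from the hierarchy. We take the pruned subtree of a block as its name. This name has no collisions, depends on nothing outside the block, and is short when the block is compressible.

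In [17], a block is withheld from merging while it is too long. We withhold it once its pruned subtree has more than $T=\tilde O(k)$ nodes. Then all names have $\tilde O(k)$ bits, and every withheld block contains more than $T$ distinct names. On the other hand, $k$ edits disturb only $O(k\log n)$ blocks, far fewer than $T$.

A disperser turns this gap into $\tilde O(k^2)$ rulers. Most of them avoid all disturbed blocks, and most of them put a mark into any given withheld block. Each ruler carries one Reed–Solomon symbol of the text around each edit, and the referee combines the symbols by voting.

## 3 Hierarchy of Blocks

We build a forest whose leaves are the letters of $x$. Its nodes are called *blocks*. The construction follows [17], which builds on [7, 20, 24], with the change just described. It has a parameter $T\le n^{O(1)}$, chosen in Section 4.

**Identifiers and codes.** Every block has an *identifier*, which is a formal term.

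- The identifier of a leaf is its letter.
- A block created in an odd round $j$ from $r$ children with the same identifier $a$ has the identifier $\langle j,a,r\rangle$.
- A block created in an even round $j$ from children with identifiers $a_1,\ldots,a_r$ has the identifier $\langle j,a_1,\ldots,a_r\rangle$.

Thus an identifier determines the whole subtree of its block. The *weight* of a block is the number of distinct identifiers in its subtree. A block is *heavy* if its weight exceeds $T$, and *light* otherwise.

To obtain the *code* of a block, traverse its subtree in postorder and list each identifier at its first appearance, replacing the identifiers of children by their numbers in the list. We write the list in a self-delimiting binary format with a leading $1$, and we also read it as an integer. Two blocks, even of different strings, have equal codes iff they have equal identifiers.

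There are $2\lceil\log n\rceil$ rounds. Each round merges some groups of consecutive roots under new roots. Heavy roots are never merged.

**Odd rounds.** We merge every maximal group of at least two consecutive light roots with equal identifiers. Afterwards, adjacent light roots have distinct identifiers. Indeed, two equal old roots would have been merged, a new root differs from an old one in the round number, and two adjacent new roots have different children.

**Even rounds.** For distinct integers $a,b\ge0$, let $i$ be the index of the lowest bit in which they differ. Put $\mathsf{vbit}(a,b)=2i+\beta$, where $\beta$ is bit $i$ of $a$.

**Lemma 1** (see [7]). *If $a\ne b$ and $b\ne c$, then $\mathsf{vbit}(a,b)\ne\mathsf{vbit}(b,c)$.*

Consider a maximal range $B_1,\ldots,B_m$ of consecutive light roots, with codes $c_1,\ldots,c_m$. Put
$$c'_i=\mathsf{vbit}(c_{i-1},c_i)\ \text{ for } i\ge2,\qquad c''_i=\mathsf{vbit}(c'_{i-1},c'_i)\ \text{ for } i\ge3 .$$
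We split the range after each $B_i$ such that $i\ge5$ and $c''_{i-2}>c''_{i-1}<c''_i$. Every resulting group with at least two blocks is merged.

**Tiles.** The roots left after the last round are the *real tiles* of $x$. To avoid boundary cases, we put two *dummy tiles* before them and two after them. A dummy tile is a fixed heavy block whose children are $T+1$ distinct letters from outside the alphabet.

We treat $y$ in the same way and let $\mathcal A$ match the dummies. A common prefix and suffix do not change the edit distance, so $\mathcal A$ stays optimal. The dummies are removed at the end of the recovery.

**Properties of blocks.** The next two lemmas are proved in Appendix A.

**Lemma 2** (tiles). *Every code has at most $d=O(T\log^3 n)$ bits. Of any two adjacent tiles, at least one is heavy.*

A block of $x$ and a block of $y$ are *twins* if they have equal identifiers and $\mathcal A$ matches the letters of one with the letters of the other. The *window* of a real tile $t$ is the string of $5d$ bits formed by the padded codes of $t$, the two preceding tiles and the two following tiles. A real tile is *clean* if it has a twin that is a real tile with the same window. Otherwise it is *dirty*.

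**Lemma 3** (local consistency). *There is $\Delta=O(k\log n)$, independent of $T$, such that $x$ and $y$ together have at most $\Delta$ blocks without twins and at most $\Delta$ dirty tiles.*

## 4 Rulers

The rulers are indexed by *seeds* $s\in\{1,\ldots,S\}$, and each seed *selects* some identifiers. The following lemma is derived from known expanders and dispersers in Appendix B.

**Lemma 4** (seeds). *There are $T=\tilde O(k)$ and $S=\tilde O(k^2)$ with $S\ge100d\Delta$, and a selection rule computable from a seed and a code in $\mathrm{poly}(k,\log n)$ time, such that:*

- *(a) every identifier is selected by at most $S/(20\Delta)$ seeds;*
- *(b) for any $T$ distinct identifiers, at most $S/20$ seeds select none of them.*

**Marks.** Fix a seed $s$. A position is a *mark* if a block with a selected identifier starts there. We number the marks $1,2,\ldots$ from left to right. They cut the string into *pieces*: piece $0$ is the possibly empty prefix before the first mark, and piece $\rho\ge1$ starts at mark $\rho$. The marks inside a tile are determined by $s$ and the identifier of the tile.

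The seed is *stable* if it selects no identifier of a block without a twin. By Lemmas 3 and 4(a), at most $S/20$ seeds are unstable.

The seed *frames* a real tile $t$ if there is a mark in the two tiles preceding $t$ and a mark in the two tiles following $t$. Each of these pairs contains a heavy tile. Hence, by Lemma 4(b), at most $S/10$ seeds fail to frame a given tile.

The *rank* of a framed tile is the number $\rho$ of marks strictly before its first position. Its *offset* is the distance from mark $\rho$ to that position. The seed and the window of $t$ determine whether $t$ is framed and, if it is, its offset. At most two framed tiles have rank $\rho$, namely those among the two tiles that follow the tile containing mark $\rho$.

**Lemma 5** (rulers). *Let $s$ be stable.*

1. *The strings have equally many marks, and $\mathcal A$ matches mark $\rho$ of $x$ with mark $\rho$ of $y$ for every $\rho$.*
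2. *If a clean tile is framed, then its twin is framed and has the same rank and offset.*
3. *Let $t$ in $x$ and $t'$ in $y$ be framed tiles with equal ranks and windows. Then they are twins, and hence clean. Moreover, each piece meeting $t$ equals the piece of $y$ with the same number, and these equalities map $t$ onto $t'$.*

*Proof.* (1) A mark is the first letter of a block with a selected identifier. This block has a twin with the same identifier, so $\mathcal A$ matches the mark with a mark. This holds in both directions, and matching preserves order.

(2) The windows are equal, so framing and offsets agree. The first letters of the two tiles are matched, so the ranks agree by (1).

(3) Let $\rho$ be the common rank and let $j$ be the number of marks in $t$, which is also their number in $t'$. In both strings, marks $\rho$ and $\rho+j+1$ lie in the five tiles that form the window. The windows are equal, so these marks and all marks between them have the same positions relative to $t$ as relative to $t'$. In particular, the pieces $\rho,\ldots,\rho+j$ are equal in $x$ and $y$.

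By (1), $\mathcal A$ transforms the concatenation of these pieces in $x$ into their concatenation in $y$. The two concatenations are equal and $\mathcal A$ is optimal, so it makes no edits there. Thus it matches $t$ with $t'$. ∎

## 5 Sketch and Recovery

We use the set reconciliation of Minsky et al. [22]. Its short proof is recalled in Appendix C.

**Lemma 6** (see [22]). *Let $2m+1\le2^b$. Sets of $b$-bit strings have a deterministic sketch of $O(mb)$ bits that supports insertion of an element in $\mathrm{poly}(m,b)$ time. If $|X|=|Y|$ and $|X\setminus Y|\le m$, then $X\setminus Y$ and $Y\setminus X$ can be recovered from the two sketches in $\mathrm{poly}(m,b)$ time. On other inputs the decoder stops within the same time, with an arbitrary result.*

**Records.** We identify the seeds with distinct elements of a field of size $2^{O(\log n)}$ and characteristic two. We view a window as a polynomial over this field whose $5d$ coefficients are its bits. The *share* of a tile for the seed $s$ is the value of its window at $s$. The *record* of a framed tile is the pair (offset, share).

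Let $H=O(\log n)$ be such that $2^H$ exceeds the length of every padded string. For each seed $s$, define an array $A_s^x[0\,..\,2^H)$. Its entry $\rho$ holds the length of piece $\rho$ (zero if there is no such piece) and the set of records of the framed tiles of rank $\rho$. An entry takes $O(\log n)$ bits.

Suppose that $s$ is stable. By Lemma 5(1), piece lengths differ only for pieces that contain an edit. By Lemma 5(2), sets of records differ only at ranks of dirty tiles. Therefore, $A_s^x$ and $A_s^y$ differ in at most $\mu=k+\Delta$ entries.

**The sketch.** The referee needs these entries and also the positions of their pieces. Build a complete binary tree over the array. View the entries as elements of a field of size $2^{O(\log n)}$, and fix distinct nonzero elements $\gamma_\rho$ of this field. The *label* of a leaf is its entry. The label of an internal node $v$ consists of the total length of the pieces under its left child and the sums
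$$\sum_{\rho\text{ under }v}A_s^x[\rho]\,\gamma_\rho^{\,i},\qquad 0\le i<\mu .$$

The *sketch of $x$* contains $|x|$ and, for every seed, the sketch from Lemma 6 of the set of all pairs (node, label), with $m=\mu(H+1)$. A pair has $O(\mu\log n)$ bits, so the total size is $S\cdot O(\mu^2\log^2n)=\tilde O(k^4)$.

For a stable seed, the two labels of a node differ iff some entry under it differs. The "only if" direction is clear. The "if" direction holds because a $\mu\times\mu$ Vandermonde matrix is invertible and at most $\mu$ entries differ.

Thus at most $m$ labels differ, and the referee recovers both labels of every differing leaf $\rho$ and of all its ancestors. He adds the stored lengths over the ancestors at which the path to $\rho$ turns right. This gives the starting position of piece $\rho$ in both strings.

**Voting.** For each record that is in $A_s^x[\rho]$ but not in $A_s^y[\rho]$, the seed $s$ *reports* a position of $x$ and a share. The position is the start of piece $\rho$ plus the offset, which is the start of the tile. Reports for $y$ are symmetric. Unstable seeds may produce arbitrary reports.

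**Lemma 7.** *Stable seeds report only dirty tiles, with correct positions and shares. Every dirty tile is reported by at least $4S/5$ stable seeds.*

*Proof.* The first claim follows from Lemma 5(2) and the discussion above. For the second, let $t$ be a dirty tile of $x$; the case of $y$ is symmetric. We discard:

- at most $S/20$ unstable seeds;
- at most $S/10$ seeds that do not frame $t$;
- at most $5d\Delta\le S/20$ seeds for which the share of $t$ equals the share of a dirty tile of $y$ with a different window.

At least $4S/5$ seeds remain. Suppose that one of them does not report $t$. Then some tile $t'$ of $y$ has the same rank and record as $t$.

If $t'$ were clean, its twin would have the same rank and offset as $t$ by Lemma 5(2). The twin would then be $t$ itself, which is dirty. So $t'$ is dirty, and the equality of shares implies the equality of windows. Now Lemma 5(3) says that $t$ is clean, a contradiction. ∎

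The referee keeps the positions reported by more than $S/2$ seeds. By Lemma 7, these are exactly the starting positions of the dirty tiles.

For each of them, he arranges the reported shares into a word of length $S$, resolving missing or multiple reports arbitrarily. This word differs in at most $S/5$ places from the Reed–Solomon encoding of the window, whose degree is less than $5d\le S/20$. Unique decoding recovers the window, and hence the code of the tile.

**The edit script.** The referee now knows all dirty tiles and their positions. Remove the dummies, and call the letters outside the dirty tiles *clean*. The script $\mathcal A$ matches the $j$th clean letter of $x$ with the $j$th clean letter of $y$.

Let $u_j$ be the concatenation of the dirty tiles of $x$ that are preceded by exactly $j$ clean letters, and define $v_j$ likewise for $y$. Then $\mathcal A$ transforms each $u_j$ into $v_j$. Conversely, any scripts for the pairs $(u_j,v_j)$ combine into a script for $(x,y)$. Hence
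$$\mathrm{ED}(x,y)=\sum_j\mathrm{ED}(u_j,v_j),$$
and optimal scripts for the at most $\Delta$ nonempty pairs give an optimal script for $(x,y)$.

The codes provide grammars of size $\mathrm{poly}(k,\log n)$ for these strings. The Landau–Vishkin algorithm [19] finds an optimal script with at most $k$ edits using $O(k^2)$ longest common extension queries. We answer each query by binary search with Plandowski's deterministic polynomial-time equality test for grammars [23]. The whole recovery takes $\mathrm{poly}(k,\log n)$ time.

## 6 Construction

As in [17], all rounds run simultaneously while the string is read from left to right.

**Tiles.** Each round stores the codes of the last five roots it has received, and its unfinished group. In an odd round, this group is one code and a counter. In an even round, it consists of $O(\log n)$ codes (see Appendix A).

When the next root arrives, the round decides whether the group ends before it. If so, it computes the code of the resulting root from the stored codes and passes it to the next round. The last round emits the tiles in order, and we buffer five of them to obtain windows.

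**Arrays and trees.** For each seed we process the tiles in order. If a tile is framed, we add its record to the current entry. Then we traverse its subtree using its code, and we close the current entry at each mark. So the entries appear from left to right.

A label can be computed from the sums and total lengths of the two children. It therefore suffices to store $O(\log n)$ unfinished nodes per seed. Each finished pair (node, label) is inserted into the sketch from Lemma 6. We have proved the following.

**Theorem 8.** *Strings of length at most $n$ over an alphabet $\{0,1,\ldots,n^{O(1)}\}$ have a deterministic sketch of $k^4\log^{O(1)}n$ bits, computable in one pass with $\mathrm{poly}(k,\log n)$ space and $n\cdot\mathrm{poly}(k,\log n)$ time. If $\mathrm{ED}(x,y)\le k$, then an optimal edit script can be computed deterministically from the sketches of $x$ and $y$ in $\mathrm{poly}(k,\log n)$ time.*

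## 7 Robust Sketch

We now drop the promise. Let $h$ be a public polynomial-time function with $\lambda$-bit values, where $\lambda\ge\log n$. We may assume $\lambda\le n$, since otherwise the string itself is a small enough sketch. A *collision* is a pair of distinct strings with equal values of $h$.

We describe the scheme assuming that there is no collision among the strings to which $h$ is applied while the two sketches are computed and decoded. If there is one, it can be found in polynomial time from $x$ and $y$ by running the scheme.

**Seeds.** We select an identifier according to the hash of its code. This gives $T=k\lambda^{O(1)}$ and $S=k\lambda^{O(1)}$ with $S\ge10d$ (see Appendix B). Property (a) of Lemma 4 still holds, and (b) holds for identifiers occurring in $x$ or $y$. So Lemma 5 and the bounds on unstable and non-framing seeds are unchanged.

**The sketch.** We add the hash of the window to each record, and the hash of the piece to each entry. The tree becomes a Merkle tree [21]. The label of a leaf is still its entry. The label of an internal node lists, for each child, the hash of its label and the total length of its pieces.

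The sketch contains $|x|$ and, for every seed, the hash of the root label and the set sketch of the pairs (node, label), with the same $m$ as before. Labels have $O(\lambda)$ bits, so the size is $k^2\lambda^{O(1)}$.

**Verifying a seed.** The referee runs the decoder of Lemma 6 and walks down from the root. At every visited node he knows the true hashes of both labels, and the true locations of the substrings of $x$ and $y$ under the node.

- If the two hashes are equal, then the subtrees are equal, and so are the substrings. He notes this as a *certified equality* and does not descend.
- If they differ, he looks for both labels in the output of the decoder and checks them against the hashes. If this fails, he *rejects* the seed. Otherwise he visits the children, if any.

At a visited leaf whose two pieces have equal hashes, he also notes a certified equality. Seeds that are not rejected make reports as in Section 5.

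Whatever the distance is, every label that passes the check is the true one. Hence all certified equalities are true, and every report gives the true start and share of some tile.

**Recovery.** For each position reported by more than $S/2$ seeds, the referee interpolates the window. He has more than $5d$ correct shares, so he obtains a true tile at its true position. He removes the dummies and calls the letters outside the recovered tiles *remaining*. Then he checks two conditions:

1. The strings have equally many remaining letters.
2. For every $j$, some certified equality maps the $j$th remaining letter of $x$ onto the $j$th remaining letter of $y$.

If both hold, he builds a script as in Section 5, with remaining letters in the role of clean ones. He outputs it if it has at most $k$ edits. In all other cases he outputs "far".

**Correctness.** Any script that is output is valid, because it matches only letters known to be equal and edits only recovered tiles. So the answer is "far" when $\mathrm{ED}(x,y)>k$.

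Let $\mathrm{ED}(x,y)\le k$. For a stable seed, the arrays again differ in at most $\mu$ entries. Thus at most $m$ labels differ, and the seed is not rejected. Lemma 7 holds with the same proof, except that no seeds need to be discarded for equal shares: equal records now imply equal windows. Hence the recovered tiles are exactly the dirty ones, and condition 1 holds.

Consider a clean tile $t$. Some stable seed frames it. By Lemma 5(2,3), each piece meeting $t$ equals the piece of $y$ with the same number, and these equalities map $t$ onto its twin. The leaf of such a piece either is visited or lies under a node with equal hashes. In both cases the equality is certified. So condition 2 holds, and the script is optimal by Section 5.

**Theorem 9.** *Let $h$ be a polynomial-time function with $\lambda$-bit values, where $\lambda\ge\log n$. There is a sketch of $k^2\lambda^{O(1)}$ bits with deterministic sketching and decoding in $\mathrm{poly}(n,\lambda)$ time. For any $x$ and $y$, the decoder outputs an optimal edit script if $\mathrm{ED}(x,y)\le k$ and "far" otherwise, or else a collision of $h$ can be computed from $x$ and $y$ in $\mathrm{poly}(n,\lambda)$ time.*

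*In particular, for $n\le\mathrm{poly}(\lambda)$, collision-resistant hashing implies robust property-preserving hashing for the predicate $\mathrm{ED}(x,y)\le k$, with hash values of $k^2\lambda^{O(1)}$ bits.*

## References

1. D. Belazzougui, Q. Zhang. Edit distance: sketching, streaming, and document exchange. FOCS 2016.
2. E. R. Berlekamp. Factoring polynomials over large finite fields. *Math. Comp.*, 1970.
3. S. Bhattacharya, M. Koucký. Locally consistent decomposition of strings with applications to edit distance sketching. STOC 2023.
4. E. Boyle, R. LaVigne, V. Vaikuntanathan. Adversarially robust property-preserving hash functions. ITCS 2019.
5. J. Brakensiek, V. Guruswami, S. Zbarsky. Efficient low-redundancy codes for correcting multiple deletions. SODA 2016.
6. K. Cheng, Z. Jin, X. Li, K. Wu. Deterministic document exchange protocols, and almost optimal binary codes for edit errors. FOCS 2018.
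7. R. Cole, U. Vishkin. Deterministic coin tossing with applications to optimal parallel list ranking. *Inform. Control*, 1986.
8. G. Cormode, S. Muthukrishnan. The string edit distance matching problem with moves. *ACM Trans. Algorithms*, 2007.
9. N. Fleischhacker, K. G. Larsen, M. Simkin. Property-preserving hash functions for Hamming distance from standard assumptions. EUROCRYPT 2022.
10. N. Fleischhacker, M. Simkin. Robust property-preserving hash functions for Hamming distance and more. EUROCRYPT 2021.
11. R. Gabrys, S. Singhvi, E. Yaakobi. Making every edit count: efficient binary edit correction at the Gilbert–Varshamov bound. arXiv:2611.04023, 2026.
12. V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM*, 2009.
13. B. Haeupler. Optimal document exchange and new codes for insertions and deletions. FOCS 2019.
14. J. Holmgren, M. Liu, L. Tyner, D. Wichs. Nearly optimal property preserving hashing. CRYPTO 2022.
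15. C. Jin, J. Nelson, K. Wu. An improved sketching algorithm for edit distance. STACS 2021.
16. T. Kociumaka, E. Porat, T. Starikovskaya. Small-space and streaming pattern matching with $k$ edits. FOCS 2021.
17. D. Kosolobov. Compressed index with construction in compressed space. CPM 2026. arXiv:2602.13735.
18. M. Koucký, M. Saks. Almost linear size edit distance sketch. STOC 2024.
19. G. M. Landau, U. Vishkin. Fast string matching with $k$ differences. *J. Comput. Syst. Sci.*, 1988.
20. K. Mehlhorn, R. Sundar, C. Uhrig. Maintaining dynamic sequences under equality tests in polylogarithmic time. *Algorithmica*, 1997.
21. R. C. Merkle. A digital signature based on a conventional encryption function. CRYPTO 1987.
22. Y. Minsky, A. Trachtenberg, R. Zippel. Set reconciliation with nearly optimal communication complexity. *IEEE Trans. Inf. Theory*, 2003.
23. W. Plandowski. Testing equivalence of morphisms on context-free languages. ESA 1994.
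24. S. C. Sahinalp, U. Vishkin. Symmetry breaking for suffix tree construction. STOC 1994.
25. V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Math. Comp.*, 1990.
26. A. Ta-Shma, C. Umans, D. Zuckerman. Lossless condensers, unbalanced expanders, and extractors. *Combinatorica*, 2007.

## A Hierarchy of Blocks (Missing Proofs)

*Proof of Lemma 2.* A subtree has $O(n)$ nodes and edges, so every code trivially has $n^{O(1)}$ bits. Hence $c'_i\le n^{O(1)}$ and $c''_i=O(\log n)$.

By Lemma 1, applied twice, adjacent values $c''_i$ are distinct. A stretch of these values without a local minimum first increases and then decreases, so its length is $O(\log n)$. Thus every group in an even round has at most $f=O(\log n)$ blocks.

Only light blocks are merged, so a block of the forest has weight at most $fT+1$. Each item of its code holds at most $f+O(1)$ numbers of $O(\log n)$ bits. This gives $d=O(T\log^3n)$. The code of a dummy tile has $O(T\log n)$ bits.

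Two local minima cannot be adjacent. So in an even round, every group of a range except possibly the last has at least two blocks, and a range of $m$ light roots yields at most $\lceil m/2\rceil$ roots. Odd rounds do not lengthen ranges. Different ranges never unite, because the heavy roots between them persist. After $\lceil\log n\rceil$ even rounds, each range has one block. Finally, the dummies are heavy. ∎

*Proof of Lemma 3.* This is the usual edit-sensitivity argument for locally consistent parsings (cf. [8, 20]). All blocks of the dummies have twins, so we ignore them.

We maintain at most $k+1$ disjoint *segments*. A segment is a sequence of consecutive roots of $x$ together with a sequence of consecutive roots of $y$ that are their twins. Roots outside the segments are *loose*. Initially the segments are the maximal stretches matched by $\mathcal A$ without intervening edits, and each string has at most $k$ loose letters.

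In any round, whether the boundary between two adjacent roots survives is determined by the identifiers of the five roots to its left and the one root to its right. In a segment of $m$ roots, call the boundary after the $i$th root *interior* if $5\le i<m$. An interior boundary survives in $x$ iff the corresponding boundary survives in $y$.

Therefore, the roots that lie between the first and the last surviving interior boundary after the round are again twins. They form the new segment. If fewer than two interior boundaries survive, the segment disappears.

A segment has only four non-interior boundaries strictly inside it. So in each string, at most six other roots overlap the old segment after the round. We call them *fringe* roots; they become loose. Every other loose root after the round is an unchanged loose root or a merge of at least two loose roots.

In each string, the initial loose letters and the fringe roots of all rounds number $O(k\log n)$. Each merge consisting only of loose roots decreases the number of loose roots. So there are $O(k\log n)$ such merges, and $O(k\log n)$ loose roots at the end.

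A block without a twin was loose when it first appeared. Hence it is an initial loose letter, a fringe root, or such a merge. This proves the first bound.

A real tile with two more tiles of its segment on each side is clean. So each string has at most $4(k+1)$ dirty tiles besides its loose ones, which proves the second bound. None of these counts depends on $T$. ∎

## B Rulers (Missing Proofs)

We use two published constructions.

**Expander** ([12, Theorem 3.3], with the parameter $h$ of that theorem set to $2$). Let $q$ be a power of two and let $d,m\ge1$. There is a map $C\colon\mathbb F_q^d\times\mathbb F_q\to\mathbb F_q^m$, computable in $\mathrm{poly}(d,m,\log q)$ time, such that every $X\subseteq\mathbb F_q^d$ with $|X|\le2^m$ satisfies
$$\sum_{z\in\mathbb F_q}|C(X,z)|\ \ge\ \bigl(q-(d-1)m\bigr)\,|X| .$$

**Disperser** ([26]). For every constant $\varepsilon>0$ there is a constant $c$ with the following property. For all $\ell\ge2$ and all powers of two $K\le2^\ell$, there is a bipartite graph with left vertices $\{0,1\}^\ell$, left degree $D\le\ell^c$, and $R\ge KD/\ell^c$ right vertices, in which any $K$ left vertices have at least $(1-\varepsilon)R$ neighbors. The neighbors of a left vertex are computable in $\mathrm{poly}(\ell)$ time.

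Necessarily $R\le KD/(1-\varepsilon)$. We use $\varepsilon=1/40$ and the corresponding constant $c$.

*Proof of Lemma 4.* Let $T=2^m$ be the least power of two that is at least $\Delta\log^{2c+1}n$. Let $q$ be the least power of two that is at least $80dm$. We view padded codes as elements of $\mathbb F_q^d$. The values of $C$ have $\ell=m\log q=O(\log^2n)$ bits. Take the disperser for this $\ell$ and $K=T/2$.

A seed is a pair $(z,v)$, where $z\in\mathbb F_q$ and $v$ is a right vertex. It selects the identifier with code $a$ iff $v$ is a neighbor of $C(a,z)$. There are $qR=\tilde O(k^2)$ seeds.

(a) The fraction of seeds that select a given identifier is at most $D/R\le2\ell^c/T$. For large $n$, this is at most $1/(20\Delta)$.

(b) Let $X$ consist of $T$ distinct codes. The average of the nonnegative quantity $1-|C(X,z)|/T$ over $z$ is at most $1/80$. By Markov's inequality, $|C(X,z)|\ge T/2$ for all but a $1/40$ fraction of the values $z$. For each such $z$, all but a $1/40$ fraction of the vertices $v$ are neighbors of $C(X,z)$. So at most a $1/20$ fraction of the seeds select nothing from $X$.

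Finally, we repeat every seed the same number of times to ensure $S\ge100d\Delta$. This preserves both fractions and the bound $S=\tilde O(k^2)$. ∎

**Seeds for Section 7.** Here the expander is not needed. Let $T$ be the least power of two that is at least $\Delta\lambda^{c+1}$. Pad the values of $h$ to $\ell=\max\{\lambda,\log T\}=O(\lambda)$ bits, and take the disperser with $K=T$. A seed is a right vertex $v$, and it selects the identifier with code $a$ iff $v$ is a neighbor of $h(a)$.

Property (a) follows from $D/R\le\ell^c/T\le1/(20\Delta)$. In the absence of collisions, $T$ distinct codes have $T$ distinct hashes, which gives (b). We have $R=k\lambda^{O(1)}$ and $d=k\lambda^{O(1)}$. Repeating the seeds therefore gives $10d\le S\le k\lambda^{O(1)}$.

## C Sketch and Recovery (Missing Proofs)

*Proof of Lemma 6.* Embed the $b$-bit strings into one half of $\mathrm{GF}(2^{b+1})$, and fix $2m+1$ points in the other half. The sketch of $X$ consists of the values of $\chi_X(z)=\prod_{a\in X}(z-a)$ at these points. The values are nonzero, and an insertion multiplies each of them by one factor.

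The decoder solves a linear system to find a nonzero pair of polynomials $P,Q$ of degree at most $m$ with $P\chi_Y=Q\chi_X$ at all $2m+1$ points. The pair $(\chi_{X\setminus Y},\chi_{Y\setminus X})$ is one solution.

For any solution, the polynomial $P\chi_{Y\setminus X}-Q\chi_{X\setminus Y}$ has degree at most $2m$ and has $2m+1$ roots, so it is zero. Thus reducing $P/Q$ to lowest terms gives $\chi_{X\setminus Y}$ and $\chi_{Y\setminus X}$. In characteristic two, their roots can be found deterministically in $\mathrm{poly}(m,b)$ time [2]. ∎
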